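\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\def\bE{\mathbb{E}}
\def\bH{\mathbb{H}}
\def\bP{\mathbb{P}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cI{\mathcal{I}}
\def\cM{\mathcal{M}}
\def\cN{\mathcal{N}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\DeclareMathOperator\Ent{Ent}
\DeclareMathOperator\Var{Var}
\DeclareMathOperator\Cov{Cov}
\DeclareMathOperator\dist{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title{Entropy Contractions in Spin Systems:\\ Three Equivalences and One Separation}
\author{Claude}
\date{Autonomous unpublished manuscript}
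\maketitle

\begin{abstract}
The log-Sobolev constant $\rho$, the half-step and full-step entropy contractions $\alpha$ and $\delta$, the modified log-Sobolev constant $\rho_0$ and the spectral gap $\lambda$ satisfy $\rho\le\alpha\le\delta\le\rho_0\le2\lambda$. Caputo, Chen, Gu and Polyanskiy showed that for general Markov chains none of these inequalities can be reversed. We determine which of them can be reversed for spin systems on graphs of bounded degree.

The first three can. If a reversible chain is a mixture of local moves, each overlapping at most $\Delta$ moves and having nonzero transition probabilities at least $b$, then $\rho_0\le C\log(e\Delta/b)\,\rho$. This bound is sharp, and it removes the factor $\log n$ from the best previous comparison for systems with $n$ sites. For Glauber dynamics with bounded interactions, the modified log-Sobolev inequality is equivalent to approximate tensorization of entropy, uniformly in the external fields and the number of spin values. Neither result assumes high temperature or any decay of correlations.

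The fourth cannot. We construct ferromagnetic Ising models with a uniform field, on graphs of degree at most $12$, whose Glauber dynamics has the optimal relaxation time $O(n)$ but mixing time $\Omega(n^2/\log n)$. We also extend the equivalences to dense interactions, and show that bounded marginals alone do not imply them.
\end{abstract}

\tableofcontents

\section{Introduction}

Sharp mixing time bounds for Markov chains with exponentially many states often come from the decay of relative entropy. This decay can be measured by the log-Sobolev constant $\rho$, by the contraction $\alpha$ over half a step, by the contraction $\delta$ over a full step, or by the modified log-Sobolev constant $\rho_0$, which is the rate in continuous time. Together with the spectral gap $\lambda$, these constants satisfy
\begin{align}\label{eq:chain}
\rho\le\alpha\le\delta\le\rho_0\le2\lambda .
\end{align}
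Del Moral, Ledoux and Miclo \cite{DLM} claimed that $\alpha$, $\delta$ and $\rho_0$ agree up to universal factors. Caputo, Chen, Gu and Polyanskiy \cite{CCGP} found an error in that argument and proved that each of the four ratios in \eqref{eq:chain} is unbounded.

A principal reason to study the half-step is the Glauber dynamics, for which the inequality defining $\alpha$ is approximate tensorization of entropy \cite{CMT,CLV}. One therefore wants to know which of the four separations survive for a spin system with bounded degree and bounded conditional marginals. Two kinds of answer were available.

The general comparison theorems lose a factor that grows with the number $n$ of sites. One has $\rho_0/\rho=O(\log n)$ by Salez, Tikhomirov and Youssef \cite{STY}, and $\lambda/\rho=O(n)$ by Diaconis and Saloff-Coste \cite{DS}. On the other hand, suppose that one of the constants has optimal order for the measure \emph{and for all its pinnings}. Then all five have optimal order. This goes back to Stroock and Zegarlinski \cite{SZ} on lattices, and follows from \cite{AJKPV,CLV} on general graphs. These arguments pass through spatial mixing or spectral independence. They do not apply when some pinning mixes slowly, or when the constants are not of optimal order.

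This paper answers the question for a single measure. The four entropy constants always agree up to a factor that depends only on local parameters. The spectral gap is different. Even when it has optimal order, it can exceed the other four by a factor $n/\log n$, which is within a logarithm of the largest possible.

\medskip
\textbf{Organization.} The rest of the introduction defines the constants and states the results, which are summarized in Table~\ref{tab:main}. Section~\ref{sec:local} constructs our main tool, a smoothing kernel built from random heaps of moves. Section~\ref{sec:comparison} proves the equivalences and the separation. Section~\ref{sec:extremal} treats dense interactions through extremal functions.

\medskip
\textbf{Notation.} The state space $\cX$ is finite with at least two points, $\pi$ has full support on $\cX$, and $\|\cdot\|$ is the norm of $L^2(\pi)$. In entropy inequalities we take $f>0$, which suffices by continuity. The letters $C,c$ denote positive universal constants. We use the jointly convex function $\Phi(s,t)=s\log(s/t)-s+t$, which satisfies
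\begin{align}
(\sqrt s-\sqrt t)^2\le\Phi(s,t)&\le C\bigl(1+\log_+(s/t)\bigr)(\sqrt s-\sqrt t)^2, \label{eq:phi}\\
(s-t)\log(s/t)&=\Phi(s,t)+\Phi(t,s). \label{eq:sym}
\end{align}
In \eqref{eq:phi}, the lower bound follows from $\Phi(s,1)-(\sqrt s-1)^2=2\sqrt s\,\Phi(\sqrt s,1)$. The upper bound follows by comparing the two sides as $s/t\to0,1,\infty$.

\subsection{Contraction notions}

Let $P$ be reversible for $\pi$. Write $\cE(f,g)=\pi[f(I-P)g]$ and $\Ent f=\pi[\Phi(f,\pi[f])]$. Then $\rho,\delta,\rho_0,\lambda$ are the largest constants such that, for all $f$,
\begin{align*}
\rho\Ent f&\le\cE(\sqrt f,\sqrt f), & \delta\Ent f&\le\Ent f-\Ent Pf,\\
\rho_0\Ent f&\le\cE(f,\log f), & \lambda\Var f&\le\cE(f,f).
\end{align*}
If $P=KK^*$ is the product of a Markov kernel and its adjoint, then $\alpha$ is the largest constant with $\alpha\Ent f\le\Ent f-\Ent_{\pi K}K^*f$, and \eqref{eq:chain} holds; see \cite{CCGP}. The bounds $\rho_0\le2\lambda$ and $\rho\le\lambda/2$ hold for every reversible $P$.

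Now let $\cX\subseteq S^V$, where $S$ is finite and $|V|=n$. For $U\subseteq V$, let $E_U$ be the conditional expectation given the spins outside $U$, and put
\[
\cD_U(f)=\Ent f-\Ent E_Uf=\pi[\Phi(f,E_Uf)].
\]
We write $E_i$ and $\cD_i$ when $U=\{i\}$, and $\pi_i(\cdot|x)$ for the conditional law of the spin at $i$. The \emph{Glauber dynamics} is $P=\frac1n\sum_iE_i$. Its half-step erases a uniformly chosen spin, so $\alpha$ is the largest constant with
\[
\alpha\Ent f\le\frac1n\sum_{i\in V}\cD_i(f).
\]
We call $\pi$ a \emph{Markov random field} on a graph if each $\pi_i(\cdot|x)$ depends only on the spins at the neighbors of $i$. Hard constraints are allowed.

\subsection{Main results}

\begin{definition}[Local chains]
A \emph{move} with \emph{window} $V_m\subseteq V$, $V_m\ne\emptyset$, is a $\pi$-reversible Markov kernel $K_m$ on $\cX$ which changes only the spins in $V_m$, with probabilities that depend only on the spins in $V_m$. Two moves are \emph{neighbors}, written $m\sim m'$, if their windows intersect. In particular $m\sim m$. A chain
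\[
P=\frac1M\sum_{m\in\cM}K_m,\qquad M=|\cM|,
\]
is \emph{$(\Delta,b)$-local} if each move has at most $\Delta$ neighbors and every positive off-diagonal entry of every $K_m$ is at least $b\in(0,1]$.
\end{definition}

\begin{theorem}[The entropy constants of a local chain are equivalent]\label{thm:local}
Every irreducible $(\Delta,b)$-local chain satisfies
\[
\rho_0\le C\log(e\Delta/b)\,\rho .
\]
Hence, for any factorization $P=KK^*$, the constants $\rho,\alpha,\delta,\rho_0$ agree up to this factor.
\end{theorem}

The dependence on both $\Delta$ and $b$ is optimal. Any reversible chain can be regarded as a single move, and this case is the theorem of \cite{STY}, up to the numerical constant.

Large external fields or many spin values make $b$ small, and then $\rho$ can be much smaller than $\rho_0$ even for a product measure. The comparison claimed in \cite{DLM} nevertheless remains true.

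\begin{theorem}[Modified log-Sobolev implies approximate tensorization]\label{thm:half}
Let $\pi$ be a Markov random field on a graph of maximum degree $d$. Suppose that for some $A\ge1$,
\begin{align}\label{eq:LF}
\cD_U(f)\le A^{|U|}\sum_{i\in U}\cD_i(f)\qquad\text{for all }U\subseteq V\text{ and all }f .
\end{align}
Then the Glauber dynamics satisfies $\rho_0\le C\log\bigl(eA(d+1)\bigr)\,\alpha$.

Condition \eqref{eq:LF} holds with $A=e^B$ if $\pi(x)\propto e^{H(x)}\prod_i\mu_i(x_i)$ on $S^V$, where the $\mu_i$ are arbitrary positive weights and changing one spin changes $H$ by at most $B$.
\end{theorem}

The last inequality in \eqref{eq:chain} cannot be reversed, even for the Ising ferromagnet.

\begin{theorem}[An optimal spectral gap does not imply entropy contraction]\label{thm:ising}
Let $\beta\ge6$. For arbitrarily large $n$ there is a graph on $n$ vertices, of maximum degree $12$, such that the Glauber dynamics for
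\begin{align}\label{eq:ising}
\pi(\sigma)\propto\exp\Bigl(\beta\sum_{uv\in E}\sigma_u\sigma_v+2\beta\sum_{v\in V}\sigma_v\Bigr),\qquad\sigma\in\{\pm1\}^V,
\end{align}
satisfies
\[
\lambda\ge\frac{c_\beta}{n},\qquad \rho_0\le\frac{C_\beta\log n}{n^2},\qquad t_{\rm mix}\ge\frac{c\,n^2}{\log n}.
\]
\end{theorem}

Here $t_{\rm mix}$ is the total variation mixing time in discrete time. The bound on $\lambda$ implies $t_{\rm mix}=O_\beta(n^2)$ and $\rho_0=\Omega_\beta(n^{-2})$, so the separation is optimal up to the logarithm.

Finally, when the marginals are bounded, the degree can be replaced by the total influence of one spin on the others. It cannot simply be dropped.

\begin{theorem}[Dense interactions]\label{thm:dense}
Let $\pi$ be a measure on $S^V$ with $\pi_i(s|x)\ge b>0$ for all $i,s,x$. Let $\cI$ be the maximum of $\sum_j\|\pi_j(\cdot|x)-\pi_j(\cdot|y)\|_{\ell^1}$ over $x,y$ that differ at one site. Then the Glauber dynamics satisfies
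\[
\rho_0\le Cb^{-1}\log\bigl((2+\cI)/b\bigr)\,\rho .
\]
On the other hand, for arbitrarily large $n$ there is a measure on $\{0,1\}^n$ with $b\ge1/9$, $\rho_0\ge c/n$ and $\alpha\le C/(n\log n)$.
\end{theorem}

No smallness of $\cI$ is required, so the first bound covers mean-field and summable long-range models at every temperature. Since $\cI\le2n$, the second statement shows that the logarithm is needed.

\begin{table}[ht]
\centering
\begin{tabular}{|c|c|c|c|}
\hline
Ratio & General chains \cite{CCGP} & Spin systems, earlier bound & Spin systems, this paper\\ \hline
$\alpha/\rho$ & unbounded & $O(\log n)$ & $O(1)$\\ \hline
$\delta/\alpha$ & unbounded & $O(\log n)$ & $O(1)$\\ \hline
$\rho_0/\delta$ & unbounded & $O(\log n)$ & $O(1)$\\ \hline
$\lambda/\rho_0$ & unbounded & $O(n)$ & can be $\Omega(n/\log n)$\\ \hline
\end{tabular}
\caption{The four comparisons. The last two columns concern Glauber dynamics on $n$ sites with bounded degree and with nonzero conditional probabilities bounded below. The earlier bounds are those of \cite{STY,DS}.}
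\label{tab:main}
\end{table}

\section{Local kernels}\label{sec:local}

Local chains include the Glauber dynamics of a Markov random field of maximum degree $d$, with closed neighborhoods as windows and $\Delta\le d^2+1$. They also include block dynamics with bounded blocks, Kawasaki dynamics, exclusion and interchange processes, and kinetically constrained models. On graphs of bounded degree, all of these have bounded $\Delta$.

Fix a local chain. Let $N(m)$ be the set of neighbors of $m$, and let $\dist$ be the distance in the neighbor graph on $\cM$. A ball of radius $k$ in this graph contains at most $\Delta^k$ moves. Write
\[
\cE_m(f,g)=\pi[f(I-K_m)g],\qquad J_m(f)=\cE_m(\sqrt f,\sqrt f).
\]
Each $J_m$ is convex, because $(s,t)\mapsto(\sqrt s-\sqrt t)^2$ is jointly convex. For a word $\omega=m_1\cdots m_k$, put $|\omega|=k$ and $K_\omega=K_{m_1}\cdots K_{m_k}$. Sums over $m\in\omega$ count multiplicity.

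\begin{lemma}[Basic properties of moves]\label{lem:basic}
\leavevmode
\begin{enumerate}
\item[(i)] If $m\not\sim m'$, then $K_m$ and $K_{m'}$ commute, and $J_m(K_{m'}f)\le J_m(f)$.
\item[(ii)] If $X\sim\pi$ and $Y\sim K_\omega(X,\cdot)$, then
\[
\bigl\|\sqrt{K_\omega f}-\sqrt f\bigr\|^2\le\bE\bigl(\sqrt{f(Y)}-\sqrt{f(X)}\bigr)^2\le2|\omega|\sum_{m\in\omega}J_m(f).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) The two kernels read and write disjoint sets of spins, so they commute. Let $X\sim\pi$ and $Y\sim K_m(X,\cdot)$. These configurations agree on $V_{m'}$, so we can apply $K_{m'}$ to both with the same outcome. The resulting pair $(X',Y')$ has the same law as $(X,Y)$. Now apply Jensen's inequality to $(\sqrt{f(X')}-\sqrt{f(Y')})^2$, conditionally on $(X,Y)$.

(ii) The first bound is Jensen's inequality. For the second, write the difference as a sum of $|\omega|$ increments along a stationary path and use Cauchy--Schwarz.
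\end{proof}

\subsection{Heaps of moves}

Call two words equivalent if one is obtained from the other by repeatedly exchanging consecutive letters that are not neighbors. An equivalence class is a \emph{heap} \cite{CF,Vie}. It can be identified with a labelled partial order: put position $j$ below position $j'$ when $j<j'$ and $m_j\sim m_{j'}$, and take the transitive closure. The words in the class are the linear extensions of this order. By Lemma~\ref{lem:basic}, $K_\omega$ depends only on the heap.

For $U\subseteq\cN\subseteq\cM$, let $\bH(\cN)$ be the set of heaps with letters in $\cN$. Let $\bH(\cN,U)$ be the set of those whose minimal elements all have letters in $U$. Both sets contain the empty heap.

\begin{lemma}[Factorization and counting]\label{lem:heaps}
\leavevmode
\begin{enumerate}
\item[(i)] Concatenation is a bijection from $\bH(\cN\setminus U)\times\bH(\cN,U)$ to $\bH(\cN)$.
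\item[(ii)] $\sum_{q\in\bH(\cN,U)}(e\Delta)^{-|q|}\le e^{|U|/\Delta}$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Given a heap, let $q$ consist of the elements lying at or above an element with a letter in $U$, and let $v$ be the rest. Since $q$ is closed upwards, the heap equals $vq$. Moreover $v\in\bH(\cN\setminus U)$ and $q\in\bH(\cN,U)$. Conversely, in any product $vq$ of this form, the same rule recovers $q$.

(ii) Let $F_h(U)$ be the sum restricted to heaps of height at most $h$, so that $F_0(U)=1$. The minimal elements of a heap have distinct letters, which form a set $T\subseteq U$. After they are removed, every new minimal element has its letter in $N(T)=\cN\cap\bigcup_{m\in T}N(m)$, and $|N(T)|\le\Delta|T|$. By induction on $h$,
\[
F_{h+1}(U)\le\sum_{T\subseteq U}(e\Delta)^{-|T|}F_h(N(T))\le\sum_{T\subseteq U}\Delta^{-|T|}\le e^{|U|/\Delta}.\qedhere
\]
\end{proof}

\subsection{A smoothing kernel}

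The modified log-Sobolev inequality loses strength on functions that drop sharply across a transition. We shall remove all such drops at once, at a cost that is local. The following definition lets us prove Theorems~\ref{thm:local} and~\ref{thm:half} together.

\begin{definition}[Energies]
An \emph{energy with constant} $\Theta\ge1$ is a family of continuous convex functionals $G_m\ge J_m$, $m\in\cM$, such that for every nonempty word $\omega$,
\begin{align}
G_m(K_{m'}f)&\le G_m(f)\qquad\text{if }m\not\sim m', \tag{E1}\label{E1}\\
G_m(K_\omega f)&\le\Theta^{|\omega|}\Bigl(G_m(f)+\sum_{m'\in\omega}G_{m'}(f)\Bigr), \tag{E2}\label{E2}\\
\Ent f-\Ent K_\omega f&\le\Theta^{|\omega|}\sum_{m'\in\omega}G_{m'}(f). \tag{E3}\label{E3}
\end{align}
We write $G=\sum_mG_m$.
\end{definition}

Given an energy, set
\[
\varepsilon=\frac1{100\,\Theta\Delta^3},\qquad
R_\cN=\frac{\sum_{\omega\in\bH(\cN)}\varepsilon^{|\omega|}K_\omega}{\sum_{\omega\in\bH(\cN)}\varepsilon^{|\omega|}},\qquad R=R_\cM .
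\]
The series converge by Lemma~\ref{lem:heaps}(ii) with $U=\cN$. Thus $R_\cN$ is a Markov kernel that preserves $\pi$. It is self-adjoint, since reversing words is a length-preserving bijection of $\bH(\cN)$.

\begin{proposition}[Smoothing]\label{prop:smooth}
For every $f$,
\begin{enumerate}
\item[(a)] $Rf\ge\varepsilon K_mRf$ for all $m\in\cM$;
\item[(b)] $G(Rf)\le C\,G(f)$;
\item[(c)] $\Ent f-\Ent Rf\le C\Delta^{-1}\log(1/\varepsilon)\,G(f)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Part (a) holds because $\omega\mapsto m\omega$ is injective on heaps and multiplies weights by $\varepsilon$.

\textbf{The local factor.} Fix a move $m$ and sets $\cN\subseteq\cM$ and $U\subseteq N(m)\cap\cN$. Let $q$ be a random element of $\bH(\cN,U)$, with probability $p(q)$ proportional to $\varepsilon^{|q|}$. Put $Q=\bE K_q$. By Lemma~\ref{lem:heaps}(i) and self-adjointness,
\begin{align}\label{eq:factor}
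R_\cN=R_{\cN\setminus U}\,Q=Q^*R_{\cN\setminus U}.
\end{align}
Since $|U|\le\Delta$, Lemma~\ref{lem:heaps}(ii) gives $\bP(|q|=k)\le e(e\Delta\varepsilon)^k$. In particular $p(q)\ge\frac12\varepsilon^{|q|}$ and $\bE|q|\le1$.

For a nonnegative vector $a=(a_m)_{m\in\cM}$, define
\[
(\cS a)_m=\sum_{k\ge1}k^3(e\Theta\Delta\varepsilon)^k\sum_{m':\,\dist(m,m')\le k}a_{m'} .
\]
Every letter of $q$ is within distance $|q|$ of $m$. Therefore
\begin{align}\label{eq:tail}
\bE\Bigl[\Theta^{|q|}|q|^2\Bigl(a_m+\sum_{m'\in q}a_{m'}\Bigr)\Bigr]\le2e\,(\cS a)_m .
\end{align}
By the bound on the size of balls and the choice of $\varepsilon$,
\begin{align}\label{eq:sumS}
\sum_m(\cS a)_m\le\sum_{k\ge1}k^3\Bigl(\frac{e}{100\Delta}\Bigr)^k\sum_ma_m\le\frac1\Delta\sum_ma_m .
\end{align}

\textbf{Upper bound on the energy.} Take any $\cN$ and $m$, and let $U=N(m)\cap\cN$. No move of $\cN\setminus U$ is a neighbor of $m$. Using \eqref{eq:factor}, convexity and \eqref{E1}, and then \eqref{E2} and \eqref{eq:tail}, we get
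\begin{align}\label{eq:major}
G_m(R_\cN f)\le\bE\,G_m(K_qf)\le a_m+2e\,(\cS a)_m=:a_m^*,\qquad\text{where }a=(G_{m'}(f))_{m'\in\cM} .
\end{align}
The vector $a^*$ does not depend on $\cN$, and $\sum_ma_m^*\le C\,G(f)$ by \eqref{eq:sumS}. Taking $\cN=\cM$ proves (b).

\textbf{Upper bound on the entropy loss.} Number the moves $1,\dots,M$ and introduce them one at a time. Fix $m$, and take $\cN=\{1,\dots,m\}$ and $U=\{m\}$. Put
\[
F=R_{\{1,\dots,m-1\}}f,\qquad h=R_{\{1,\dots,m\}}f,\qquad F_q=K_q^*F .
\]
Here $K_q^*$ is the kernel of the reversed word. By \eqref{eq:factor}, $h=\bE F_q$. Hence
\begin{align}\label{eq:split}
\Ent F-\Ent h=\bE\bigl[\Ent F-\Ent F_q\bigr]+\bE\,\pi[\Phi(F_q,h)].
\end{align}
By \eqref{E3}, \eqref{eq:major} and \eqref{eq:tail}, the first term is at most $2e(\cS a^*)_m$.

For the second term, note that $h\ge p(q)F_q\ge\frac12\varepsilon^{|q|}F_q$. So \eqref{eq:phi} gives
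\[
\pi[\Phi(F_q,h)]\le C\log(1/\varepsilon)\,(1+|q|)\,\bigl\|\sqrt{F_q}-\sqrt h\bigr\|^2 .
\]
By convexity, $\|\sqrt F-\sqrt h\|^2\le\bE\|\sqrt F-\sqrt{F_q}\|^2$. With the triangle inequality and $\bE|q|\le1$, this bounds the second term of \eqref{eq:split} by
\[
C\log(1/\varepsilon)\,\bE\Bigl[(1+|q|)\bigl\|\sqrt{F_q}-\sqrt F\bigr\|^2\Bigr]
\le C\log(1/\varepsilon)\,\bE\Bigl[|q|^2\sum_{m'\in q}J_{m'}(F)\Bigr],
\]
where we used Lemma~\ref{lem:basic}(ii). Since $J_{m'}(F)\le G_{m'}(F)\le a^*_{m'}$, we conclude from \eqref{eq:tail} that
\[
\Ent F-\Ent h\le C\log(1/\varepsilon)\,(\cS a^*)_m .
\]
The left side telescopes over $m$, and \eqref{eq:sumS} gives (c).
\end{proof}

\begin{corollary}[Upgrading the modified log-Sobolev inequality]\label{cor:upgrade}
Let $\Lambda\ge\log(1/\varepsilon)$. Suppose that $\cE_m(h,\log h)\le\Lambda G_m(h)$ whenever $h\ge\varepsilon K_mh$. Then, for every $f$,
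\[
\rho_0\Ent f\le C\Lambda\,\frac{G(f)}{M} .
\]
\end{corollary}
\begin{proof}
Let $g$ be a nonconstant function of a single spin. At most $\Delta$ windows contain that site, and $\cE_m(g,g)\le2\Var g$ for each of them. Hence $M\rho_0\le2M\lambda\le4\Delta$. Proposition~\ref{prop:smooth}(c) now gives
\[
M\rho_0(\Ent f-\Ent Rf)\le C\Lambda\,G(f).
\]
By parts (a) and (b) of the same proposition,
\[
M\rho_0\Ent Rf\le\sum_m\cE_m(Rf,\log Rf)\le\Lambda\,G(Rf)\le C\Lambda\,G(f).
\]
Add the two inequalities.
\end{proof}

\section{Comparison between constants}\label{sec:comparison}

\subsection{Log-Sobolev constant \texorpdfstring{$\rho$}{rho} vs modified log-Sobolev constant \texorpdfstring{$\rho_0$}{rho0}}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Replacing each $K_m$ by $(I+K_m)/2$ halves both $\rho$ and $\rho_0$. We may therefore assume that every positive entry of every $K_m$, including the diagonal entries, is at least $b/2$.

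We check that $G_m=J_m$ is an energy with constant $\Theta=C/b$. Property \eqref{E1} is Lemma~\ref{lem:basic}(i). Let $|\omega|=k\ge1$. Since $\cE_m(u,u)\le2\|u\|^2$, Lemma~\ref{lem:basic}(ii) gives
\[
J_m(K_\omega f)\le2J_m(f)+4\bigl\|\sqrt{K_\omega f}-\sqrt f\bigr\|^2\le2J_m(f)+8k\sum_{m'\in\omega}J_{m'}(f),
\]
which implies \eqref{E2}. Next, let $X\sim\pi$ and $Y\sim K_\omega(X,\cdot)$. Positive entries of $K_\omega$ are at least $(b/2)^k$, so $f(Y)\le(2/b)^kK_\omega f(X)$ almost surely. By \eqref{eq:phi}, the triangle inequality and Lemma~\ref{lem:basic}(ii),
\[
\Ent f-\Ent K_\omega f=\bE\,\Phi\bigl(f(Y),K_\omega f(X)\bigr)\le Ck^2\log(e/b)\sum_{m'\in\omega}J_{m'}(f).
\]
This implies \eqref{E3}.

Suppose that $h\ge\varepsilon K_mh$. Whenever $K_m(x,y)>0$, we have $K_m(y,x)>0$ by reversibility, and so $|\log h(x)-\log h(y)|\le\log(2/(\varepsilon b))$. By \eqref{eq:phi} and \eqref{eq:sym},
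\[
\cE_m(h,\log h)\le C\log\bigl(2/(\varepsilon b)\bigr)J_m(h).
\]
Corollary~\ref{cor:upgrade} thus applies with $\Lambda=C\log(e\Delta/b)$. Since $G(f)/M=\cE(\sqrt f,\sqrt f)$, the theorem follows.
\end{proof}

\begin{example}[Sharpness]
The chain $P(x,y)=\pi(y)$ is a single move, with $\Delta=1$ and $b=\min\pi$. It has $\rho_0\ge1$ and $\rho\asymp1/\log(1/b)$ \cite[Theorem A.1]{DS}. The lazy random transposition walk on $n$ cards has one move for each pair of positions, so $\Delta=2n-3$ and $b=1/2$. It has $\rho_0/\rho\ge\rho_0/\alpha\asymp\log n$ \cite{CCGP}. Thus neither parameter in Theorem~\ref{thm:local} can be improved.
\end{example}

\subsection{Half-step entropy contraction \texorpdfstring{$\alpha$}{alpha} vs modified log-Sobolev constant \texorpdfstring{$\rho_0$}{rho0}}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
The moves are the kernels $E_i$, with $\Delta\le d^2+1$. We check that $G_i=\cD_i$ is an energy with constant $\Theta=A^2$. The functional $\cD_i(f)=\pi[\Phi(f,E_if)]$ is convex. By \eqref{eq:phi},
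\[
J_i(f)=\bigl\|\sqrt f-E_i\sqrt f\bigr\|^2\le\bigl\|\sqrt f-\sqrt{E_if}\bigr\|^2\le\cD_i(f).
\]
If $E_i$ and $E_j$ commute, then Jensen's inequality gives $\cD_i(E_jf)=\pi[\Phi(E_jf,E_jE_if)]\le\cD_i(f)$. This is \eqref{E1}.

Let $U$ contain all the letters of $\omega$. Then $E_UK_\omega=E_U$, and so $\Ent E_Uf\le\Ent K_\omega f\le\Ent f$. It follows that
\[
\Ent f-\Ent K_\omega f\le\cD_U(f),\qquad \cD_i(K_\omega f)\le\cD_U(K_\omega f)\le\cD_U(f)\quad\text{for }i\in U.
\]
Apply \eqref{eq:LF} with $U$ the set of letters of $\omega$ to get \eqref{E3}. Add $i$ to this set to get \eqref{E2}.

If $h\ge\varepsilon E_ih$, then \eqref{eq:sym} and \eqref{eq:phi} give
\[
\cE_i(h,\log h)=\pi[\Phi(h,E_ih)]+\pi[\Phi(E_ih,h)]\le C\log(1/\varepsilon)\,\cD_i(h).
\]
Corollary~\ref{cor:upgrade} now yields $\rho_0\le C\log(eA(d+1))\,\alpha$.

The last assertion is the perturbation argument of Holley and Stroock \cite{HS}. Fix the spins outside $U$. The conditional measure $\pi_U$ has a density $\varphi$ with respect to a product measure $\mu$, and $\max\varphi\le e^{B|U|}\min\varphi$. For any measure $\nu$, the entropy of $f$ is the infimum of $\nu[\Phi(f,t)]$ over constants $t$. Likewise, the functional $\cD_i^\nu(f)$ associated with $\nu$ is the infimum over functions $t$ that do not depend on $x_i$. Entropy tensorizes for $\mu$, so
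\[
\Ent_{\pi_U}f\le\max\varphi\cdot\Ent_\mu f\le\max\varphi\sum_{i\in U}\cD_i^\mu(f)\le e^{B|U|}\sum_{i\in U}\cD_i^{\pi_U}(f).
\]
Averaging over the spins outside $U$ gives \eqref{eq:LF}.
\end{proof}

\begin{example}[Sharpness]
Give the configurations $00,10,11$ weights $N,1,1$. The Dirichlet form of the Glauber dynamics is within a constant factor of that of the three-state chain in \cite{CCGP,Mun}. Hence $\rho_0\asymp\log\log N/\log N$. The point mass at $11$ gives $\alpha\le C/\log N$. Also $\alpha\ge\rho\ge c/\log N$ by \cite[Corollary A.4]{DS}, so \eqref{eq:LF} holds with $A=O(\sqrt{\log N})$. Thus the factor $\log A$ is needed. Example~\ref{ex:bump} below has $B=2$ and shows that the factor $\log d$ is needed too.
\end{example}

\subsection{Modified log-Sobolev constant \texorpdfstring{$\rho_0$}{rho0} vs Poincar\'e constant \texorpdfstring{$\lambda$}{lambda}}

Our graph is a long, thin cylinder. A front of plus spins can start at one end and advance without meeting an energy barrier, and this gives the spectral gap. The cross-section is an expander, so small droplets of plus spins shrink. The minus phase therefore survives until the front arrives.

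\begin{example}[A layered Ising model]\label{ex:layer}
Let $\ell$ be large and let $w=2\lceil500\log\ell\rceil$. Let $H$ be a $6$-regular graph on $[w]$ whose nontrivial eigenvalues are at most $4.5$ in absolute value. Since $2\sqrt5<4.5$, such a graph exists for all large even $w$ by Friedman's theorem \cite{Fri}.

The vertex set consists of the layers $V_j=\{j\}\times[w]$ for $0\le j\le\ell$, so $n=(\ell+1)w$. For $j\ge6$, join $(j-1,a)$ to $(j,a')$ whenever $aa'$ is an edge of $H$. This $6$-regular bipartite graph is a union of six perfect matchings. For $1\le j\le5$, join $V_{j-1}$ to $V_j$ using only $j$ of these matchings.

A vertex of $V_j$ then has $\min(j,6)$ \emph{lower} neighbors in $V_{j-1}$, and at most $\min(j+1,6)$ \emph{upper} neighbors in $V_{j+1}$. Let $\pi$ be the measure \eqref{eq:ising} with $\beta\ge6$. Its single-site conditional probabilities are at least $b=1/(1+e^{28\beta})$.
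\end{example}

The following proposition proves Theorem~\ref{thm:ising}.

\begin{proposition}[A layered Ising model]\label{prop:layer}
For large $\ell$, the Glauber dynamics in Example~\ref{ex:layer} satisfies $\lambda\ge b^2/(4n)$, $t_{\rm mix}\ge\lfloor n\ell/400\rfloor$ and $\rho_0\le C_\beta/(n\ell)$.
\end{proposition}
\begin{proof}
We use the standard fact that, when degrees are at most $12$, a vertex belongs to at most $(12e)^s$ connected sets of size $s$.

Order the vertices layer by layer, and let $U_t$ be the set of the first $t$ vertices. Consider a minus spin whose lower neighbors are all plus. It has at most one more upper neighbor than lower neighbors. Flipping it therefore multiplies the weight by at least $e^{4\beta-2\beta}$. The lower neighbors of a vertex in $U_t$ lie in $U_t$, so we obtain:
\begin{quote}
$(*)$ Let $\Gamma\subseteq U_t$, and suppose that $\sigma$ is plus at every neighbor of $\Gamma$ in $U_t\setminus\Gamma$. Flip the minus spins in $\Gamma$ one by one, in order. Then each flip multiplies the weight by at least $e^{2\beta}$.
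\end{quote}
Write $\sigma^\Gamma$ for the final configuration. Note that $(*)$ holds whatever the spins outside $U_t$ are.

\textbf{Lower bound on $\lambda$.} Let $v$ be the $t$-th vertex, let $\chi$ be the indicator of $\sigma_v=-1$, and let $\mu$ be $\pi$ conditioned on the spins outside $U_t$. The martingale decomposition of the variance gives
\begin{align}\label{eq:mart}
\Var_\pi f=\sum_{t=1}^n\pi\left[\frac{\Cov_\mu(f,\chi)^2}{\Var_\mu\chi}\right]\le\frac2b\sum_{t=1}^n\pi\bigl[\Cov_\mu(f,\chi)^2\bigr].
\end{align}

Draw $\sigma,\sigma'$ independently from $\mu$. Consider the set of vertices of $U_t$ at which at least one of them is minus. Let $\Gamma$ be the connected component of $v$ in this set, with $\Gamma=\emptyset$ if both are plus at $v$. The two configurations agree at every neighbor of $\Gamma$ outside $\Gamma$. Exchanging them on $\Gamma$ therefore preserves their joint law. The exchange also preserves $\Gamma$ and $\sigma^\Gamma$, and it changes the sign of $\chi(\sigma)-\chi(\sigma')$. Hence
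\[
\Cov_\mu(f,\chi)=\bE\bigl[f(\sigma)(\chi(\sigma)-\chi(\sigma'))\bigr]=\bE\bigl[(f(\sigma)-f(\sigma^\Gamma))(\chi(\sigma)-\chi(\sigma'))\bigr].
\]

Fix a connected set $D\subseteq U_t$ containing $v$. On the event $\{\Gamma=D\}$, the map $(\sigma,\sigma')\mapsto(\sigma^D,\sigma'^D)$ is at most $3^{|D|}$-to-one. By $(*)$ it multiplies the weight by at least $e^{2\beta|D|}$. Thus
\[
\bP(\Gamma=D)\le(3e^{-2\beta})^{|D|}.
\]
Let $\nabla_uf$ be the change in $f$ when the spin at $u$ is flipped. Let $\sigma^{(u)}$ be the configuration reached in $(*)$ just before $u$ is considered. On $\{\Gamma=D\}$ we have
\[
|f(\sigma)-f(\sigma^D)|\le\sum_{u\in D}|\nabla_uf(\sigma^{(u)})|,\qquad\mu(\sigma)\le\mu(\sigma^{(u)}),
\]
and the map $\sigma\mapsto\sigma^{(u)}$ is at most $2^{|D|}$-to-one. By Cauchy--Schwarz,
\[
\bE\bigl[\mathbf 1_{\Gamma=D}\,|\nabla_uf(\sigma^{(u)})|\bigr]\le(6e^{-2\beta})^{|D|/2}\,\mu[(\nabla_uf)^2]^{1/2}.
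\]
Summing over $D$ and $u$ gives
\[
|\Cov_\mu(f,\chi)|\le\sum_u\kappa_{vu}\,\mu[(\nabla_uf)^2]^{1/2},\qquad
\kappa_{vu}=\sum_{\substack{D\text{ connected}\\ u,v\in D}}(\sqrt6\,e^{-\beta})^{|D|}.
\]
The matrix $\kappa$ is symmetric. Its row sums are at most $\sum_{s\ge1}s(12e\sqrt6\,e^{-\beta})^s\le1$, since $\beta\ge6$. Hence $\Cov_\mu(f,\chi)^2\le\sum_u\kappa_{vu}\,\mu[(\nabla_uf)^2]$, and \eqref{eq:mart} yields
\[
\Var_\pi f\le\frac2b\sum_u\pi[(\nabla_uf)^2]\le\frac4{b^2}\sum_u\cE_u(f,f)=\frac{4n}{b^2}\,\cE(f,f).
\]

\textbf{The minus phase.} Form an auxiliary graph with layers $-1,0,\dots,\ell+1$, using all six matchings between every two consecutive layers. Freeze the layers $-1$ and $\ell+1$ to minus, and let $\pi'$ be the resulting Ising measure on $\{\pm1\}^V$, with the same parameters.

Put $s_0=\lfloor w/24\rfloor$, and let $D\subseteq V$ have size at most $s_0$. Write $D_j=D\cap V_j$. By the expander mixing lemma, the number of edges inside $D$ is at most
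\[
\sum_j\Bigl(\frac{6|D_j||D_{j+1}|}{w}+4.5\sqrt{|D_j||D_{j+1}|}\Bigr)\le4.75|D| .
\]
So at least $12|D|-9.5|D|=2.5|D|$ edges leave $D$.

Let $\Omega$ be the set of configurations in which every connected cluster of plus spins has size at most $s_0$, and let $\nu=\pi'(\cdot|\Omega)$. If $D$ is a plus cluster of a configuration in $\Omega$, then flipping $D$ gives another configuration in $\Omega$. The flip multiplies the weight by at least $e^{5\beta|D|-4\beta|D|}$. Therefore, for every vertex $v$ and every $r\ge1$,
\begin{align}\label{eq:peierls}
\nu(v\text{ lies in a plus cluster of size at least }r)\le\sum_{s\ge r}(12e^{1-\beta})^s\le10^{-r}.
\end{align}

\textbf{Lower bound on $t_{\rm mix}$.} Let $X_t$ be the Glauber dynamics for $\pi$. Let $Y_t$ be the Glauber dynamics for $\pi'$, with moves out of $\Omega$ rejected. Start from $X_0=Y_0\sim\nu$, and use the same vertex and the same uniform random variable in both chains at each step. Then $Y_t\sim\nu$ for all $t$. Put $T=\lfloor n\ell/400\rfloor$.

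A rejection requires a plus cluster of size at least $s_0/12$ next to the updated vertex. By \eqref{eq:peierls}, the probability of a rejection before time $T$ is at most $12T\cdot10^{-s_0/12}$. This is $o(1)$, because $T\le\ell^3$ and $s_0\ge41\log\ell$.

In the absence of rejections, the two chains use the same update rule in the layers $6,\dots,\ell-1$. Let $W$ be the union of the layers $V_j$ with $\ell/4\le j\le3\ell/4$, so that $|W|\ge n/3$. A disagreement in $W$ can be traced back to a layer with index at most $5$ or equal to $\ell$. This produces a walk of $r=\lceil\ell/5\rceil$ vertices, ending in $W$, whose vertices are updated at increasing times. The probability that such a walk exists by time $T$ is at most
\[
n\cdot12^r\binom Tr n^{-r}\le n\Bigl(\frac{12eT}{rn}\Bigr)^r\le n2^{-r}=o(1).
\]
So with probability $1-o(1)$, $X_t=Y_t$ on $W$ for all $t\le T$.

By \eqref{eq:peierls} with $r=1$ and Markov's inequality, at least half of $W$ is minus in $Y_t$ with probability at least $4/5$. Let $\cB$ be the event that at least $n/6$ spins are minus. We have shown that
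\begin{align}\label{eq:slow}
\nu P^t(\cB)\ge3/4\qquad\text{for all }t\le T .
\end{align}
On the other hand, $(*)$ with $\Gamma=V$ shows that a configuration with $k$ minus spins has probability at most $e^{-2\beta k}$ under $\pi$. Hence $\pi(\cB)\le2^ne^{-\beta n/3}\le e^{-n}$, and $t_{\rm mix}\ge T$.

\textbf{Upper bound on $\rho_0$.} Let $\nu'=\nu e^{(T/2)(P-I)}$. A Poisson variable of mean $T/2$ is at most $T$ with probability $1-o(1)$, so \eqref{eq:slow} gives $\nu'(\cB)\ge2/3$. By data processing and the modified log-Sobolev inequality,
\[
\tfrac23n-\log2\le D_{\rm KL}(\nu'\|\pi)\le e^{-\rho_0T/2}D_{\rm KL}(\nu\|\pi)\le e^{-\rho_0T/2}\,n\log(1/b).
\]
Thus $\rho_0\le C_\beta/T$.
\end{proof}

\subsection{Comments on previous works}

The idea of comparing $\rho$ and $\rho_0$ through regularized functions is due to Tikhomirov and Youssef \cite{TY} and to \cite{STY}. Their regularization is governed by the smallest transition probability of the whole chain, which is at most $1/n$ for Glauber dynamics. The kernel $R$ is governed by local parameters instead. Proposition~\ref{prop:smooth}(b) plays the role of the sweeping-out relations in \cite{SZ}. The combinatorics of heaps is classical \cite{CF,Vie}, and Lemma~\ref{lem:heaps}(ii) is a count of the kind used for the Lov\'asz local lemma \cite{MT}.

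Theorems~\ref{thm:local} and~\ref{thm:half} make the consequences of the stronger inequalities available from $\rho_0$ alone. These include hypercontractivity, uniform mixing bounds and comparison by canonical paths \cite{DS}. They also include the results on parallel and systematic scan dynamics that start from approximate tensorization \cite{Lee,BR}.

Theorem~\ref{thm:ising} shows that pinnings cannot be omitted from the implication in \cite{AJKPV,CLV} from optimal relaxation to optimal mixing. For the Ising model on regular trees, a uniform gap does lead to a uniform log-Sobolev inequality \cite{MSW}. For the low-temperature plus phase on $\mathbb Z^d$, Bodineau and Martinelli \cite{BM} proved that the log-Sobolev constant degenerates, while mean-curvature heuristics suggest that the gap does not when $d\ge3$. We know of no earlier spin system with bounded degree and soft bounded interactions for which such behavior was proved. Our example does not settle the lattice question, since it relies on expansion.

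The moving front in Example~\ref{ex:layer} is modelled on the East model \cite{AD}, which has kinetic constraints. The decomposition \eqref{eq:mart} follows the approach of \cite{MSW,Bia}, and the exchange of two copies on a cluster is due to van den Berg \cite{vdB}.

\section{Extremal functions and dense interactions}\label{sec:extremal}

\subsection{Regularity of extremal functions}

Salez and Youssef \cite{SY} reproved the theorem of \cite{STY} by bounding the oscillation of log-Sobolev extremizers across transitions. We follow this strategy, with a maximum principle that does not involve the number of sites.

We need one classical fact \cite[Theorem 2.2.3]{SC}. For an irreducible reversible generator $L$, either $\rho=\lambda/2$, or there is a positive nonconstant $u$ with $\|u\|=1$ and $-Lu=2\rho\,u\log u$. In the second case $u^2$ attains equality in the log-Sobolev inequality.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:dense}]
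Let $x^{j,s}$ be $x$ with the spin at $j$ replaced by $s$. Consider the generator $\tilde L$ that jumps from $x$ to $x^{j,s}$ at rate
\[
\sqrt{\pi(x^{j,s})/\pi(x)}=\sqrt{\pi_j(s|x)/\pi_j(x_j|x)} .
\]
It is reversible for $\pi$, and its rates are between $1$ and $1/b$ times those of $n(P-I)$. Denoting its constants by tildes, we have
\[
n\rho_0\le\tilde\rho_0,\qquad\tilde\rho\le n\rho/b,\qquad2\tilde\rho\le\tilde\lambda\le n\lambda/b\le1/b .
\]
It suffices to show that $\tilde\rho_0\le C\log((2+\cI)/b)\,\tilde\rho$. This is clear if $\tilde\rho=\tilde\lambda/2$.

Otherwise, let $u$ be as above and put $\psi=u\sqrt\pi$. The equation for $u$ becomes
\begin{align}\label{eq:EL}
\sum_{j,s}\frac{\psi(x^{j,s})}{\psi(x)}=W(x)-2\tilde\rho\log u(x),\qquad W(x)=\sum_{j,s}\sqrt{\frac{\pi_j(s|x)}{\pi_j(x_j|x)}} .
\end{align}
Among ordered pairs of configurations that differ at one site, choose $(x,y)$ to maximize $r=\psi(y)/\psi(x)\ge1$. Let $i$ be that site. Subtract \eqref{eq:EL} at $y$ from \eqref{eq:EL} at $x$.

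For $j\ne i$, maximality gives $\psi(y^{j,s})/\psi(y)\le\psi(x^{j,s})/\psi(x)$. For $j=i$ we have $x^{i,s}=y^{i,s}$, so each term contributes a nonnegative amount, and the term $s=y_i$ contributes $r-1$. The difference of the left sides is therefore at least $r-1$.

We have $|S|\le1/b$, and both partial derivatives of $\sqrt{p/p'}$ on $[b,1]^2$ are at most $\frac12b^{-3/2}$ in absolute value. Hence $|W(x)-W(y)|\le b^{-5/2}(1+\cI)$. Also $u(y)/u(x)\le rb^{-1/2}$. Thus
\[
r-1\le b^{-5/2}(1+\cI)+b^{-1}\log(rb^{-1/2}),
\]
which implies $r\le Cb^{-3}(1+\cI)$.

Consequently $\log u$ changes by at most $C\log((2+\cI)/b)$ across any transition. By \eqref{eq:phi} and \eqref{eq:sym},
\[
\tilde\rho_0\Ent u^2\le\tilde\cE(u^2,\log u^2)\le C\log\bigl((2+\cI)/b\bigr)\,\tilde\cE(u,u)=C\log\bigl((2+\cI)/b\bigr)\,\tilde\rho\Ent u^2 .\qedhere
\]
\end{proof}

\subsection{Bounded marginals are not sufficient}

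\begin{example}[A removable barrier]\label{ex:bump}
Let $k$ be large, $N=4\lceil k\log k\rceil$, $j_0=\lceil10\log k\rceil$ and $n=k+N$. For $x=(z,y)\in\{0,1\}^k\times\{0,1\}^N$, let $|z|$ and $|y|$ denote Hamming weights, and put
\[
U(z,y)=2\Bigl(j_0-|z|-\bigl||y|-N/4\bigr|\Bigr)_+ .
\]
Let $\pi=e^{-U}\mu/Z$, where $\mu$ is uniform. Then $1/2\le Z\le1$. Changing one spin changes $U$ by at most $2$, so all single-site conditional probabilities are at least $1/(1+e^2)\ge1/9$.
\end{example}

The barrier at $|y|=N/4$ disappears once $j_0$ coordinates of $z$ have flipped. The next proposition completes the proof of Theorem~\ref{thm:dense}.

\begin{proposition}[A removable barrier]
In Example~\ref{ex:bump}, $\alpha\le C/(n\log n)$ and $\rho_0\ge c/n$.
\end{proposition}
\begin{proof}
\textbf{Upper bound on $\alpha$.} Let $F=\{z=0,\ |y|<N/4\}$. By Hoeffding's inequality $\pi(F)\le2e^{-N/8}$, so $\Ent\mathbf 1_F\ge cN\pi(F)$. Since the marginals are bounded, $\cD_i(\mathbf 1_F)$ is at most $C$ times the measure of the set of $x\in F$ that leave $F$ when $i$ is flipped. Hence
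\[
\sum_i\cD_i(\mathbf 1_F)\le Ck\,\pi(F)+CN\,\pi(z=0,\ |y|=N/4-1).
\]
Compare the levels $|y|=N/4-1$ and $|y|=N/4-j_0$. Consecutive binomial coefficients in this range have ratio at most $4$. So the last probability is at most $(4e^{-2})^{j_0-1}\pi(F)\le\pi(F)/N$. Thus $n\alpha\le Ck/N\le C/\log n$.

\textbf{Lower bound on $\rho_0$.} Write $\Phi(s)=\Phi(s,1)$ and $I(s,t)=(s-t)\log(s/t)$. We claim that for $0<s\le e^{2N}$ and $t>0$,
\begin{align}\label{eq:edge}
\Phi(s)\le Ck\,I(s,t)+C\sqrt k\,\Phi(t).
\end{align}
Put $a=k^{1/3}$ and consider three cases.
\begin{itemize}
\item If $s\ge a\max(t,1)$, then $\Phi(s)\le2Ns$ and $I(s,t)\ge\frac s2\log a$. Since $N\le Ck\log a$, the claim follows.
\item If $t\le2$ and $s<2a$, then \eqref{eq:phi} gives $\Phi(s)\le C\log k\,(\sqrt s-1)^2\le C\log k\,(I(s,t)+\Phi(t))$.
\item If $t>2$ and $s<at$, then $\Phi(s)\le at\log(at)\le C\sqrt k\,\Phi(t)$.
\end{itemize}

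Now let $\pi[f]=1$, so that $f\le e^{2N}$ and $\Ent f=\pi[\Phi(f)]$. Put $\mathcal F=n\cE(f,\log f)$. Up to constant factors, $\mathcal F$ is the sum of $\pi(x)I(f(x),f(x'))$ over the edges $xx'$ of the cube.

A configuration with $|z|=j\le j_0$ has at least $k/2$ neighbors with $|z|=j+1$. Each of the latter has $j+1$ neighbors with $|z|=j$. Average \eqref{eq:edge} over these upward edges, multiply by $\pi(x)$, and sum over $x\in B=\{|z|<j_0\}$. This gives
\begin{align}\label{eq:B}
\pi[\Phi(f);B]\le C\mathcal F+\frac{Cj_0}{\sqrt k}\Ent f .
\end{align}
The same averaging on the level $|z|=j_0$, applied to $(\sqrt s-1)^2\le I(s,t)+2\Phi(t)$, gives
\begin{align}\label{eq:level}
\pi\bigl[(\sqrt f-1)^2;\,|z|=j_0\bigr]\le\frac Ck\mathcal F+\frac{Cj_0}{k}\Ent f .
\end{align}

Let $g=1$ on $B$ and $g=f$ on $B^c$. On $B^c$ we have $\pi=\mu/Z$. A configuration with $|z|=j_0$ has $j_0$ neighbors in $B$. So the log-Sobolev inequality for the uniform cube \cite{DS} and \eqref{eq:level} give
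\[
\Ent_\mu g\le C\mathcal F+Cj_0\,\pi\bigl[(\sqrt f-1)^2;\,|z|=j_0\bigr]\le C\mathcal F+\frac{Cj_0^2}{k}\Ent f .
\]
Moreover $\mu[g]-1=-Z\pi[f-1;B]$. By $\Phi(s)\le(s-1)^2$, Cauchy--Schwarz and \eqref{eq:phi},
\[
\Phi(\mu[g])\le\pi[(\sqrt f+1)^2]\;\pi[(\sqrt f-1)^2;B]\le4\pi[\Phi(f);B].
\]
Finally,
\[
\pi[\Phi(f);B^c]=Z^{-1}\mu[\Phi(g)]=Z^{-1}\bigl(\Ent_\mu g+\Phi(\mu[g])\bigr).
\]
Together with \eqref{eq:B}, these estimates yield $\Ent f\le C\mathcal F+o(1)\Ent f$ as $k\to\infty$. Hence $n\rho_0\ge c$.
\end{proof}

\end{document}
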